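\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\sinc}{\operatorname{sinc}}
\newcommand{\Av}{\mathsf{A}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Radiation from head-on collisions of solitary waves\\ in the FPU lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine what is lost when two small solitary waves of the Fermi-Pasta-Ulam lattice collide head on. For waves of width $\eps^{-1}$ and comparable amplitude, the radiation has $\ell^2$ norm of exact order $\eps^{2k-5/2}$, where $k\ge4$ is the first order at which the potential differs from the Toda potential, and we compute the constant. For smooth potentials we also find the energy lost by each wave, and we prove that all such collisions are elastic if and only if the potential is the Toda potential on an interval $[0,r_0]$. The collision is stable for all time under $\ell^2$ perturbations whose norm is a fixed small fraction of that of the waves.
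\end{abstract}

\section{Introduction}

Solitons of an integrable system leave a collision with the energy they brought to it. Without integrability one expects some of this energy to stay behind as radiation, and one would like to know how much, and whether the amount can be zero. We answer both questions for head-on collisions of small solitary waves in the Fermi-Pasta-Ulam (FPU) lattice
\begin{equation}\label{FPUq}
\ddot q_j=V'(q_{j+1}-q_j)-V'(q_j-q_{j-1}),\qquad j\in\Z .
\end{equation}
With $r_j=q_{j+1}-q_j$ and $p_j=\dot q_j$, the energy $H=\sum_j\frac12p_j^2+V(r_j)$ is conserved, and we take $(r,p)\in\ell^2$. We scale the potential so that $V''(0)=V'''(0)=1$. It then agrees through third order with $\tilde V(r)=e^r-1-r$, the potential of the integrable Toda lattice \cite{Toda}.

The waves in question have amplitude $\eps^2$, width $\eps^{-1}$ and $\ell^2$ norm $\eps^{3/2}$, and are close to Korteweg-de Vries (KdV) solitons. Friesecke and Pego constructed them \cite{FP1} and proved their stability in weighted spaces \cite{FP234}. Mizumachi proved stability in $\ell^2$ \cite{Miz09} and treated trains of co-propagating waves which move apart \cite{Miz11,Miz13}. Hoffman and Wayne \cite{HW08} showed that two counterpropagating waves survive their collision, with an error of at most $\eps^{7/2-\eta}$ at all later times. Their stability theorem admits $\ell^2$ perturbations of size $\eps^{9/2+\eta}$ and allows them to grow by a factor $\eps^{-3/2}$. They later constructed solutions which are free of radiation in one direction of time \cite{HW09}, but left open whether any are free of it in both. Shen, Kevrekidis, Sen and Hoffman \cite{SKSH} showed that \eqref{FPUq} follows a Toda two-soliton with error $\eps^{11/2-2\eta}$ for times up to $\eps^{-1-\eta}$, and their simulations indicate that the exponent $11/2$ is sharp. The radiation was also observed numerically in \cite{BN}. We know of no earlier rigorous lower bound for it.

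For partial differential equations, inelasticity was proved by Martel and Merle \cite{MM} for the quartic KdV equation, and by Martel, Merle and Mizumachi \cite{MMM} for the BBM equation. Mu\~noz \cite{Mu} showed that, in a class of generalized KdV equations, only the integrable ones have elastic collisions. These works concern one wave overtaking another. For head-on collisions of water waves, a formal calculation of Byatt-Smith \cite{BS} predicts a loss of amplitude of fifth order. A different rigidity question, for the Toda system of three particles, is studied in \cite{KKT}.

Our main result, in the generic case $V''''(0)\ne1$, is that two waves with amplitudes $\kappa_+^2$ and $\kappa_-^2$ radiate the energy
\begin{equation}\label{generic}
\mathcal E=\frac{32}{2835}\,\big(V''''(0)-1\big)^2\,\kappa_+^2\kappa_-^2\,(\kappa_+^7+\kappa_-^7)\,(1+o(1)).
\end{equation}
Thus the residual has norm of exact order $\eps^{11/2}$, and there is no pure two-soliton solution. Theorem \ref{thm:main} gives the corresponding formula for every finite order of contact between $V$ and $\tilde V$. It also shows that perturbations of size up to $\delta_0\eps^{3/2}$ grow by at most a constant factor. Theorem \ref{thm:pure} gives the loss of each wave separately. Theorem \ref{thm:rigid} covers infinite order of contact, and shows that elastic collisions characterize the Toda potential among all smooth ones.

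The proof follows the solution through four stages:
\begin{enumerate}
\item The waves approach. Each evolves as if the other were absent.
\item They overlap. We compare with the Toda two-soliton and compute the first correction.
\item For a time of order $\eps^{-3}$ the correction travels with the waves and exchanges energy with them. It obeys a linearized KdV equation, which we solve explicitly.
\item The radiation has fallen behind, and a local stability estimate shows that the energy of each wave has settled.
\end{enumerate}
We treat only small waves of comparable amplitude. Large waves, very unequal waves and overtaking collisions remain open.

\section{Main Results}

Fix $k\ge4$ and assume
\begin{itemize}
\item {\bf H$_k$} \quad $V\in C^k$, \quad $V(0)=V'(0)=0$, \quad $V^{(j)}(0)=1$ for $2\le j\le k-1$.
\end{itemize}
Put $\mu=V^{(k)}(0)-1$, which may be zero. Hypothesis {\bf H$_4$} is that of \cite{HW08}. Tildes mark objects belonging to the Toda lattice, and we write $W=V-\tilde V$ and $n(r)=V'(r)-r$.

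We place the unknowns on the lattice $\frac12\Z$ by setting $u(j)=r_j$ and $u(j-\frac12)=-p_j$. The norm and inner product of $\ell^2(\frac12\Z)$ are $\|\cdot\|$ and $\la\cdot,\cdot\ra$. Let $\chi$ be the indicator function of $\Z$, let $\sigma=2\chi-1$, and let
\[
Df(x)=f(x+\tfrac12)-f(x-\tfrac12),\qquad \nabla f(x)=f(x+\tfrac12)-f(x),\qquad \Av f(x)=\int_{x-1/2}^{x+1/2}f .
\]
Then $D$ is skew-adjoint, $D\sigma=-\sigma D$, and \eqref{FPUq} becomes
\begin{equation}\label{FPU}
\dot u=-DH'(u),\qquad H'(u)=u+\chi\,n(u).
\end{equation}
This equation is invariant under the \emph{reflection} $u\mapsto\sigma u(-x,t)$ and the \emph{time reversal} $u\mapsto u(-x,-t)$. Solutions of norm $O(\eps^{3/2})$ are global and remain of that size, by conservation of $H$. Any two of them satisfy
\begin{equation}\label{gronwall}
\|u(t)-u^*(t)\|\le e^{C\eps^{3/2}|t-s|}\|u(s)-u^*(s)\| .
\end{equation}

The solitary wave of speed $c=c(\kappa)=\sinh\kappa/\kappa$ has even profiles $R,P$ which solve
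\begin{equation}\label{profile}
cR=\Av P,\qquad cP=\Av V'(R).
\end{equation}
For the Toda lattice, $e^{\tilde R}-1=\sinh^2\kappa\,\sech^2\kappa x$. For $\alpha\in\{+,-\}$ let $\sigma_+=1$, $\sigma_-=\sigma$, and
\[
S_\alpha(\kappa,\tau)=\sigma_\alpha\big[\chi R(x-\tau)+(1-\chi)P(x-\tau)\big].
\]
Then $S_\alpha(\kappa,\gamma+\alpha ct)$ solves \eqref{FPU}. We write $c_\alpha=c(\kappa_\alpha)$ and $\Sigma(\kappa,\tau)=S_+(\kappa_+,\tau_+)+S_-(\kappa_-,\tau_-)$.

Throughout, $\kappa=\eps\beta$ with $\beta$ in a compact interval $I\subset(\frac12,\infty)$, which we enlarge slightly when parameters are modulated. Constants depend only on $V,k,I$, and $o(1)$ refers to $\eps\to0$, uniformly in all other parameters. Let $\phi_\beta(y)=\beta^2\sech^2\beta y$, let $X$ be the space of even functions $f$ with $f\cosh y\in H^2(\R)$, and write $(R,P)(x)=\eps^2(\Phi,\Psi)(\eps x)$. In Appendix A.1 we obtain the following by the method of \cite{FP1}.
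\begin{itemize}
\item {\bf P1} $\Phi$ and $\Psi$ are $C^1$ functions of $\beta$ with values in $X$. Both equal $\phi_\beta+o(1)$, and their $\beta$-derivatives equal $\partial_\beta\phi_\beta+o(1)$.
\item {\bf P2} $\Phi-\tilde\Phi$ and $\Psi-\tilde\Psi$ both equal $\eps^{2k-6}(\rho_\beta+o(1))$ in $X$, where $\rho_\beta$ is smooth and all its derivatives are $O(e^{-|y|})$. Their norms are also at most $C\eps^{-4}\|W'(\eps^2\tilde\Phi)\|_X$.
\end{itemize}
By {\bf P1}, the energy $h(\kappa)=H(S_\alpha(\kappa,\tau))$ satisfies $h'(\kappa)=4\kappa^2(1+o(1))$. Slowly varying sequences are asymptotically orthogonal to $\sigma$ times such sequences, so {\bf P1} also gives
\begin{equation}\label{ident}
\|\Sigma(\kappa,\tau)-\Sigma(\kappa^*,\tau^*)\|\ge C^{-1}\eps^{3/2}\sum_\alpha\min\big(1,|\beta_\alpha-\beta^*_\alpha|+\eps|\tau_\alpha-\tau_\alpha^*|\big).
\end{equation}

Given phases $\tau_\pm$, put $\Delta=|\tau_+-\tau_-|$ and $y_\alpha=\alpha\eps(x-\tau_\alpha)$. Thus $y_\alpha>0$ ahead of the wave $\alpha$. Define
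\[
\|f\|_\alpha=\|e^{y_\alpha/4}f\|,\quad \|f\|_{\alpha,\loc}=\|\sech(y_\alpha/4)f\|,\quad \psi_\alpha=1+\tanh(y_\alpha/4),\quad a=\frac\eps4,\quad T=\frac{16k|\log\eps|}{\eps}.
\]
Finally let
\[
\Gamma_k(\kappa,\kappa')=\frac1{16}\int_\R\Big(\frac{d}{dx}\sum_{j=2}^{k-2}\frac{j-1}{j+1}\,\frac{\phi_\kappa(x)^j}{j!}\int_\R\frac{\phi_{\kappa'}^{\,k-1-j}}{(k-1-j)!}\Big)^2dx .
\]
This function is homogeneous of degree $4k-5$. It is positive because the powers of $\phi_\kappa$ are linearly independent. Since $\int((\sech^4)')^2=\frac{512}{315}$, we have $\Gamma_4(\kappa,\kappa')=\frac{32}{2835}\kappa^9\kappa'^2$.

\begin{thm}\label{thm:main}
Assume {\bf H$_k$}. There are positive constants $\eps_0,\delta_0,b,C$ such that the following holds for $\eps<\eps_0$. Let $u$ solve \eqref{FPU} with
\[
u(t_0)=\Sigma(\kappa^0,\tau^0)+v_0,\qquad \kappa_\pm^0\in\eps I,\qquad \Delta_0=\tau_-^0-\tau_+^0\ge T,\qquad\|v_0\|\le\delta_0\eps^{3/2},
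\]
and put $\delta=\|v_0\|+e^{-\eps\Delta_0/8}$. Then there are continuous, piecewise $C^1$ functions $\kappa_\alpha(t),\tau_\alpha(t)$, with $\tau_+-\tau_-$ increasing and vanishing at a time $t_*$, such that $v=u-\Sigma(\kappa,\tau)$ has these properties.
\begin{enumerate}
\item[(i)] For all $t\in\R$ we have $\eps^{1/2}|\kappa_\alpha(t)-\kappa^0_\alpha|\le C(\delta+\eps^{2k-5/2})$ and
\[
\|v(t)\|\le C\big(\delta+\eps^{7/2}e^{-\eps\Delta(t)/8}+\eps^{2k-5/2}\mathbf 1_{t\ge t_*}\big).
\]
\item[(ii)] As $t\to+\infty$, $\kappa_\alpha$ has a limit $\bar\kappa_\alpha$, $\dot\tau_\alpha\to\alpha c(\bar\kappa_\alpha)$, $\|\psi_\alpha^{1/2}v\|\to0$, and
\[
H(v(t))\to\mathcal E:=H(u)-h(\bar\kappa_+)-h(\bar\kappa_-).
\]
If $e^{a|x|}v_0\in\ell^2$, then $\|v(t)\|_\alpha=O(e^{-b\eps^3t})$. The time-reversed statements hold as $t\to-\infty$.
\item[(iii)] If $\|v_0\|\le\eps^{2k-2}$, then
$\ \mathcal E=\mu^2\big(\Gamma_k(\kappa_+^0,\kappa_-^0)+\Gamma_k(\kappa_-^0,\kappa_+^0)\big)+o(\eps^{4k-5})$.
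\end{enumerate}
\end{thm}

Since $H(v)=\frac12\|v\|^2(1+O(\|v\|))$, part (iii) shows that the term $\eps^{2k-5/2}$ in (i) is optimal when $\mu\ne0$. For $k=4$ it gives \eqref{generic}. The order $\eps^{3/2}$ allowed for $v_0$ is also optimal, because a perturbation of that order can remove one of the waves.

\begin{thm}\label{thm:pure}
Assume {\bf H$_k$}, and let $\eps$ be small, $\kappa_\pm\in\eps I$ and $\gamma_\pm\in\R$.
\begin{enumerate}
\item[(i)] There is exactly one solution $U$ with $\|U(t)-\sum_\alpha S_\alpha(\kappa_\alpha,\gamma_\alpha+\alpha c_\alpha t)\|\to0$ as $t\to-\infty$. Every solution such that $\|u(t)-\Sigma(\kappa,\tau(t))\|\to0$ and $\tau_--\tau_+\to+\infty$ as $t\to-\infty$ is of this form.
\item[(ii)] If $\mu\neq0$, then $U(t)$ does not approach a sum of translates of two fixed solitary waves in $\ell^2$ as $t\to+\infty$.
\item[(iii)] If $V\in C^\infty$, the outgoing waves of $U$ satisfy
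$\ h(\kappa_\alpha)-h(\bar\kappa_\alpha)=\mu^2\Gamma_k(\kappa_\alpha,\kappa_{-\alpha})+o(\eps^{4k-5})$.
\end{enumerate}
\end{thm}

For $k=4$, part (iii) says that the amplitude $\kappa_+^2$ decreases by $\frac{16}{2835}\mu^2\kappa_+^8\kappa_-^2+o(\eps^{10})$. This is of fifth order in the amplitudes, as in \cite{BS}. We call the collision $U$ \emph{elastic} if $\mathcal E=0$.

\begin{thm}\label{thm:rigid}
Let $V\in C^\infty$ satisfy {\bf H$_4$}. All collisions $U$ with $\kappa_\pm$ sufficiently small and $\frac12\le\kappa_+/\kappa_-\le2$ are elastic if and only if $V(r)=e^r-1-r$ on some interval $[0,r_0]$ with $r_0>0$.
\end{thm}

These results rest on a stability theorem for receding waves and a description of the collision itself. The first involves the quantity
\[
E_\alpha=H(S_\alpha)+\la H'(S_\alpha),u-S_\alpha\ra ,
\]
which is the energy of the wave $\alpha$ corrected to first order.

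\begin{thm}\label{thm:stab}
Assume {\bf H$_4$}. There are $\delta_0,C>0$ such that the following holds for small $\eps$. Let $u(t_0)=\Sigma(\kappa^0,\tau^0)+v_0$ with $\kappa^0_\pm\in\eps I$ and $\Delta_0=\tau_+^0-\tau_-^0>0$. Put $\omega=\eps^{3/2}e^{-\eps\Delta_0/8}$, and suppose that $\|v_0\|+\omega\le\delta_0\eps^{3/2}$. Let $v_1$ solve \eqref{FPU} with $v_1(t_0)=v_0$. Then there are $C^1$ parameters starting from $(\kappa^0,\tau^0)$ such that $v=u-\Sigma(\kappa,\tau)$ and $v_2=v-v_1$ satisfy, for $t\ge t_0$,
\begin{gather}
\|v\|+\|v_2\|_\alpha+\eps^{1/2}|\kappa_\alpha-\kappa_\alpha^0|+\eps^{-1/2}|\dot\tau_\alpha-\alpha c(\kappa^0_\alpha)|\le C(\|v_0\|+\omega),\label{stab1}\\
|E_\alpha(t)-E_\alpha(t_0)|\le C\big(\|\psi_\alpha(t_0)^{1/2}v_0\|^2+\omega^2\big).\label{stab2}
\end{gather}
The conclusions of Theorem \ref{thm:main}(ii) hold as $t\to+\infty$, and $E_\alpha\to h(\bar\kappa_\alpha)$. If only one wave is present, the same is true with $\omega=0$.
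\end{thm}

For the second result, let $\lambda=\tanh\frac{\kappa_+}2\tanh\frac{\kappa_-}2$ and $d_\alpha=\kappa_\alpha^{-1}\operatorname{artanh}\lambda=\frac14\kappa_{-\alpha}+O(\eps^3)$. Given $x_0\in\R$, let
\[
\tau_\alpha^\inn=x_0+\alpha(c_\alpha t-d_\alpha),\qquad\tau_\alpha^\out=x_0+\alpha(c_\alpha t+d_\alpha),
\]
and let $\Sigma^\inn,\Sigma^\out$ be the corresponding sums of waves. With $\phi_\pm=\phi_{\beta_\pm}$, put
\[
f_\alpha=\frac14\sum_{j=2}^{k-2}\frac{\phi_\alpha^j}{j!}\int_\R\frac{\phi_{-\alpha}^{\,k-1-j}}{(k-1-j)!}.
\]

\begin{thm}\label{thm:finite}
Assume {\bf H$_k$}, and let $\eps$ be small. There is a solution $U$ of \eqref{FPU} such that
\begin{align}
&\|\cosh(\eps^2(x-x_0))(U-\Sigma^\inn)\|\le C\eps^{7/2}e^{at}&&(t\le0),\label{fin1}\\
&\|U-\Sigma^\out\|\le C(\eps^{7/2}e^{-at}+\eps^{2k-5/2})&&(0\le t\le T),\label{fin2}\\
&U=\Sigma^\out+\eps^{2k-2}\sum_\alpha\sigma_\alpha(A_\alpha\phi_\alpha'-\mu f_\alpha')(y_\alpha)+o(\eps^{2k-5/2})&&(t=T).\label{fin3}
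\end{align}
In \eqref{fin3} the $A_\alpha$ are bounded constants, $y_\alpha$ refers to $\tau_\alpha^\out$, and the error is in $\ell^2$.
\end{thm}

\begin{proof}
We start from the Toda two-soliton \cite{Toda}. Let $\xi_\pm=\kappa_\pm(x-x_0\mp c_\pm t)$ and
\begin{equation}\label{tau}
L=\log(\cosh\xi_+\cosh\xi_--\lambda\sinh\xi_+\sinh\xi_-),\qquad \Pi=-\chi L_t+(1-\chi)DL .
\end{equation}
Then $L_{tt}=e^{D^2L}-1$. Hence $\tilde u=D\Pi$ solves the Toda lattice and $\dot\Pi=-\tilde H'(\tilde u)$. With $\theta_\pm=\tanh\xi_\pm$ we have
\[
(1+\lambda)(1-\lambda\theta_+\theta_-)=(1+\lambda\theta_+)(1-\lambda\theta_-)+\lambda(1-\theta_+)(1+\theta_-).
\]
This identity, and the one obtained by changing the signs of $\theta_\pm$, show that
\begin{equation}\label{todaasym}
|\tilde u-\tilde\Sigma^\inn|\mathbf 1_{t\le0}+|\tilde u-\tilde\Sigma^\out|\mathbf 1_{t\ge0}\le C\eps^4e^{-\eps(|x-x_0|+|t|)} .
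\end{equation}
Put $\hat u=\tilde u-\tilde\Sigma^\inn$ and $\varpi(t)=\min(1,e^{at})$. Since $d_\alpha=O(\eps)$, we have $\|\hat u\|\le C\eps^{7/2}\varpi$ for all $t$.

Now let $\bar u=\Sigma^\inn+\hat u$, and look for $U=\bar u+z$. The equation for $z$ is
\begin{equation}\label{zeq}
\dot z=-Dz-D\chi\big[F_1+F_2+n(\bar u+z)-n(\bar u)\big].
\end{equation}
Here, with all waves on their incoming lines and $\mathcal I_n(A,B)=n(A+B)-n(A)-n(B)$,
\[
F_1=\mathcal I_n(S_+,S_-)-\mathcal I_{\tilde n}(\tilde S_+,\tilde S_-),\qquad F_2=\hat u\int_0^1\big[n'(\Sigma+s\hat u)-\tilde n'(\tilde\Sigma+s\hat u)\big]ds .
\]
By {\bf P2} the last integrand is $O(\eps^{2k-4})$, so $\|F_2\|\le C\eps^{2k-1/2}\varpi$. To expand $F_1$, use $\mathcal I_{\tilde n}(A,B)=(e^A-1)(e^B-1)$ and $\mathcal I_{W'}(A,B)=AB\int_0^1\!\int_0^1W'''(sA+s'B)\,ds\,ds'$. By {\bf P1} and {\bf P2}, on $\Z$ we have $F_1=\eps^{2k-2}(G+G_1)(y_+,y_-)$, where
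\[
G=\frac{\mu}{(k-1)!}\big[(\phi_++\phi_-)^{k-1}-\phi_+^{k-1}-\phi_-^{k-1}\big]+\rho_+\phi_-+\phi_+\rho_- .
\]
Functions with index $\pm$ are evaluated at $y_\pm$, and $G_1$ and its first derivatives are $o(1)e^{-|y_+|-|y_-|}$. In particular $\|D\chi F_1\|\le C\eps^{2k-3/2}e^{-\eps|t|}$.

Solve \eqref{zeq} by Duhamel's formula from $t=-\infty$, using the unitary group $e^{-tD}$, in the set where $\|z(t)\|\le\eps^2\varpi(t)$ for $t\le T$. There $|\bar u|+|z|\le C\eps^2$, so the Duhamel map has Lipschitz constant $C\eps^2(a^{-1}+T)=o(1)$. Its fixed point satisfies $\|z\|\le C\eps^{2k-5/2}\varpi$. With the weight $\cosh(\eps^2(x-x_0))$ the group has norm at most $e^{C\eps^2|t|}$, and the bounds on $F_1,F_2$ for $t\le0$ are unchanged. The same argument therefore gives \eqref{fin1}.

To find the leading term of $z$, write $\chi=\frac12(1+\sigma)$ and define
\[
Z_\alpha=-\frac14G-\frac14\int_{y_{-\alpha}}^\infty\partial_{y_\alpha}G\,dy_{-\alpha},\qquad z_0=\eps^{2k-2}(Z_++\sigma Z_-).
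\]
Then $4\partial_{y_{-\alpha}}Z_\alpha=(\partial_{y_\alpha}-\partial_{y_{-\alpha}})G$. Since $\partial_x=\eps(\partial_{y_+}-\partial_{y_-})$ and $\partial_t=-\eps(c_+\partial_{y_+}+c_-\partial_{y_-})$, Taylor's theorem gives $\|\dot z_0+Dz_0+\eps^{2k-2}D\chi G\|\le C\eps^{2k+1/2}\varpi$. The terms of \eqref{zeq} involving $G_1$, $F_2$ and $n(\bar u+z)-n(\bar u)$ have time integrals $o(\eps^{2k-5/2})$. Hence $\|z-z_0\|=o(\eps^{2k-5/2})$ for $t\le T$.

For $t\ge0$ write
\[
U-\Sigma^\out=(\tilde u-\tilde\Sigma^\out)+\sum_\alpha\big[(S_\alpha-\tilde S_\alpha)^\inn-(S_\alpha-\tilde S_\alpha)^\out\big]+z .
\]
By {\bf P2} the bracket equals $\frac12\beta_{-\alpha}\eps^{2k-2}\sigma_\alpha\rho_\alpha'(y_\alpha)+o(\eps^{2k-5/2})$. With \eqref{todaasym} this proves \eqref{fin2}. At $t=T$ we may replace $Z_\alpha$ by $-\frac14\partial_{y_\alpha}\int_\R G\,dy_{-\alpha}$. Because $\int\phi_{-\alpha}=2\beta_{-\alpha}$, this equals $-\mu f_\alpha'-\frac12\beta_{-\alpha}\rho_\alpha'+A_\alpha\phi_\alpha'$. The terms in $\rho'_\alpha$ cancel, and \eqref{fin3} follows.
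\end{proof}

Approaching waves are handled by the one-wave case of Theorem \ref{thm:stab}.

\begin{lemma}\label{lem:approach}
Let $u$ be as in Theorem \ref{thm:main}. There are $C^1$ parameters, defined from $t_0$ until the time $t_1$ at which $\Delta=T$, such that
\[
\|v(t)\|\le C\|v_0\|+C\eps^2e^{-a\Delta(t)},\qquad \eps^{1/2}|\kappa_\alpha-\kappa_\alpha^0|+\eps^{-1/2}|\dot\tau_\alpha-\alpha c(\kappa^0_\alpha)|\le C\|v_0\| .
\]
\end{lemma}

\begin{proof}
Let $u^\alpha$ and $v_1$ be the solutions with data $S_\alpha(\kappa_\alpha^0,\tau_\alpha^0)+v_0$ and $v_0$. Take for $\kappa_\alpha,\tau_\alpha$ the parameters which Theorem \ref{thm:stab} assigns to $u^\alpha$. Then $\dot\Delta\le-2$ and $\|u^\alpha-v_1\|_\alpha\le C\eps^{3/2}$, so
\[
\|(u^+-v_1)(u^--v_1)\|\le C\eps^3e^{-a\Delta}.
\]
The function $z=u-u^+-u^-+v_1$ vanishes at $t_0$ and satisfies $\dot z=-Dz-D\chi[n(u)-n(u^+)-n(u^-)+n(v_1)]$. The bracket is at most $C|u^+-v_1||u^--v_1|+C\eps^{3/2}|z|$. Since $\eps^{3/2}\ll a$, Gronwall's inequality gives $\|z\|\le C\eps^2e^{-a\Delta}$. Finally $v=z-v_1+\sum_\alpha(u^\alpha-S_\alpha)$.
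\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i) and (ii)]
For $t\le t_0$ apply Theorem \ref{thm:stab} after time reversal. On $[t_0,t_1]$ apply Lemma \ref{lem:approach}. From $t_1$ on, freeze $\kappa_\alpha$ and continue the phases linearly with speeds $\alpha c_\alpha$. Choose $x_0$ and the origin of time so that these lines are $\tau_\alpha^\inn$. Then $t_1=-T/2+O(1)$. With $U$ from Theorem \ref{thm:finite}, estimates \eqref{fin1} and \eqref{gronwall} give
\begin{equation}\label{uU}
\|u(t)-U(t)\|\le C(\|v_0\|+\eps^{2k+7/2}),\qquad t_1\le t\le T.
\end{equation}
Use the phases $\tau^\inn$ for $t\le-1/\eps$ and $\tau^\out$ for $t\ge1/\eps$, and interpolate linearly in between, at a cost $O(\eps^{7/2})$. Then $t_*=0$, and \eqref{fin1}, \eqref{fin2} and \eqref{uU} give (i) up to time $T$. After decreasing $\delta_0$ we can apply Theorem \ref{thm:stab} at time $T$, with $\omega\le\eps^{4k}$. This gives the rest of (i), and (ii). For the exponential rate, note that the flow preserves the condition $e^{a|x|}u\in\ell^2$.
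\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pure}(i) and (ii)]
After a translation in time, any pair of lines $\gamma_\alpha+\alpha c_\alpha t$ is the pair $\tau_\alpha^\inn$ for some $x_0$. So existence follows from Theorem \ref{thm:finite}.

Now let $u$ be as in the second sentence of (i). Choose $t'$ so that $\tau_--\tau_+\ge2T$ and $\|u-\Sigma(\kappa,\tau)\|\le\eps^2$ for $t\le t'$. Apply Lemma \ref{lem:approach} from time $-N$, and call the parameters $\kappa^N,\tau^N$. By \eqref{ident}, $|\tau^N_\alpha-\tau_\alpha|\le1/\eps$ as long as the lemma applies and $t\le t'$. So it applies on all of $[-N,t']$. As $N\to\infty$ we have $\kappa^N_\alpha\to\kappa_\alpha$ and $\dot\tau^N_\alpha\to\alpha c_\alpha$ uniformly. Along a subsequence $\tau_\alpha^N$ converges to a line, and in the limit $u$ is within $O(e^{at})$ of the two waves moving on these lines. The same is true of the corresponding $U$, so $u=U$ by \eqref{gronwall} with $s\to-\infty$. By \eqref{ident}, different lines give different asymptotics. This proves (i).

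Theorem \ref{thm:main} applies to $U$ with $t_0$ very negative. Suppose that $U(t)$ approaches a sum of translates of two fixed waves. Near each of $\tau_\pm(t)$, $U$ is locally asymptotic to a nonzero wave, so one of the two translates stays within bounded distance of $\tau_+(t)$ and the other of $\tau_-(t)$. Then $v(t)$ is asymptotically concentrated near these two points, where it tends to zero. Hence $\mathcal E=0$, which contradicts Theorem \ref{thm:main}(iii) if $\mu\ne0$.
\end{proof}

Sections 3 and 4 prove Theorem \ref{thm:stab}. The use of exponential weights goes back to Pego and Weinstein \cite{PW} and, for lattices, to \cite{FP234}. The splitting $v=v_1+v_2$ and the virial estimate for $v_1$ are due to Mizumachi \cite{Miz09}, and $E_\alpha$ is a version of the corrected speed in \cite{Miz13}. To reach perturbations of size $\eps^{3/2}$ we keep the gradient term in the virial identity, which plays the role of local smoothing in the $L^2$ theory of KdV solitons \cite{MT}. Section 5 proves Theorems \ref{thm:main}(iii) and \ref{thm:pure}(iii), and Section 6 proves Theorem \ref{thm:rigid}.

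\section{Coordinates Near Two Receding Waves}

We work in the setting of Theorem \ref{thm:stab} and write out the estimates for $\alpha=+$. Those for $\alpha=-$ follow by reflection. For a single wave, delete all terms which involve the other one.

\subsection{The Modulation Equations}

Freeze $\beta=\kappa_\alpha^0/\eps$, write $\phi=\phi_\beta$, and let $\zeta_1=\phi$ and $\zeta_2=\int_{-\infty}^y\partial_\beta\phi$. We determine the parameters from the four conditions
\begin{equation}\label{perp}
\la v_2,\sigma_\alpha\zeta_i(y_\alpha)\ra=0,\qquad i=1,2,\quad\alpha=\pm .
\end{equation}
They hold at $t_0$, where $v_2=0$. They make sense afterwards, because $u-v_1$ solves a linear equation with bounded coefficients, so that $v_2$ stays in both weighted spaces. We have
\begin{equation}\label{v2}
\dot v_2=-Dv_2-D(\chi g)-\ell_+-\ell_-,
\end{equation}
where
\[
g=n(u)-n(v_1)-n(S_+)-n(S_-),\qquad \ell_\alpha=\dot\kappa_\alpha\partial_\kappa S_\alpha+(\dot\tau_\alpha-\alpha c_\alpha)\partial_\tau S_\alpha .
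\]
Put $m_\alpha=(m^1_\alpha,m^2_\alpha)=(\dot\beta_\alpha,\eps(\alpha\dot\tau_\alpha-c_\alpha))$, $\Theta=e^{-a(\tau_+-\tau_-)}$, and
\[
N_\alpha=\|v_2\|_\alpha+\|v_1\|_{\alpha,\loc}+\eps^{3/2}\Theta .
\]
We argue on a time interval on which
\begin{equation}\label{boot}
\|v\|+\|v_1\|+\eps^{3/2}\Theta+\sum_\alpha\big(\|v_2\|_\alpha+\eps^{1/2}|\kappa_\alpha-\kappa_\alpha^0|\big)\le\delta_1\eps^{3/2}.
\end{equation}
Here $\delta_1$ is a small constant, and $\eps$ is small depending on $\delta_1$. With $y=y_+$, {\bf P1} and Taylor's theorem give
\begin{gather}
\ell_+=\eps^2\big[m^1_+\partial_\beta\phi-m_+^2\phi'+O(\delta_1|m_+|e^{-|y|})\big],\qquad\|\ell_-\|_+\le C\eps^{3/2}\Theta|m_-|,\label{ell}\\
|g-\eps^2\phi v_2|\le C\big(\delta_1\eps^2+|v_1|+|v_2|\big)|v_2|+C|S_+||v_1|+C|S_-||S_++v|\quad\text{on }\Z.\label{g}
\end{gather}
The last two terms of \eqref{g} have $\|\cdot\|_+$ norms at most $C\eps^2\|v_1\|_{+,\loc}$ and $C\eps^{7/2}\Theta$.

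\begin{lemma}\label{lem:mod}
As long as \eqref{boot} holds, \eqref{perp} defines $C^1$ parameters, and $|m_\alpha|\le C\eps^{3/2}N_\alpha$. In particular $|\dot\tau_\alpha-\alpha c(\kappa_\alpha^0)|\le C\delta_1\eps^2$ and $\Theta(t)\le\Theta(t_0)e^{-2a(t-t_0)}$.
\end{lemma}

\begin{proof}
Differentiating \eqref{perp} gives
\[
\la\ell_++\ell_-,\zeta_i\ra+m_+^2\la v_2,\zeta_i'\ra=\la v_2,D\zeta_i-\eps c_+\zeta_i'\ra+\la\chi g,D\zeta_i\ra .
\]
We have $|D\zeta_i-\eps c_+\zeta_i'|\le C\eps^3e^{-|y|}$ and $|D\zeta_i|\le C\eps e^{-|y|}$. By \eqref{g} and the Cauchy-Schwarz inequality, the right side is $O(\eps^{5/2}N_+)$. The quadratic terms, for instance, contribute at most $C\eps(\|v_1\|+\|v_2\|)\|v_2\|_+$. By \eqref{ell}, the left side is $2\eps(Bm_+)_i+O(\delta_1\eps|m_+|+\eps\Theta|m_-|)$, where $B$ is triangular with diagonal entries $\int\phi\,\partial_\beta\phi=2\beta^2$. So the Jacobian of \eqref{perp} is invertible and the implicit function theorem applies. Moreover $|m_\pm|\le C\eps^{3/2}N_\pm+C\Theta|m_\mp|$. This gives first $|m_\pm|\le C\eps^3$ and then the claim.
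\end{proof}

\subsection{The Energy of Each Wave}

\begin{lemma}\label{lem:energy}
As long as \eqref{boot} holds, $|\dot E_\alpha|\le C\eps^3N_\alpha^2$, and
\begin{equation}\label{Hexp}
E_\alpha=h(\kappa_\alpha)+\la H'(S_\alpha),v\ra+O(\eps^3\Theta),\qquad H(u)=E_++E_-+\tfrac12\|v\|^2(1+O(\eps^{3/2}))+O(\eps^3\Theta).
\end{equation}
\end{lemma}

\begin{proof}
The expansions follow from Taylor's theorem, since $\sum_x|S_+S_-|\le C\eps^3\Theta$. Write $S=S_+$. From $\dot S=-DH'(S)+\ell_+$, \eqref{FPU} and the skew-adjointness of $D$, we get
\begin{equation}\label{Edot}
\dot E_+=\la H''(S)\ell_+,u-S\ra+\big\la DH'(S),\,H'(u)-H'(S)-H''(S)(u-S)\big\ra .
\end{equation}
Now use $|DH'(S)|\le C\eps^3e^{-|y|}$, $\|u-S\|_{+,\loc}\le CN_+$, \eqref{ell} and Lemma \ref{lem:mod}.
\end{proof}

\section{Stability and the Proof of Theorem \ref{thm:stab}}

Let $y=\eps(x-\tau(t))$ with $1+\eps^2/30\le\dot\tau\le2$, and let $\psi$ be either $1+\tanh(y/4)$ or $e^{y/2}$. In both cases $D\psi\le(1+\frac1{96}\eps^2+O(\eps^3))\psi_x$. Summation by parts therefore gives, for any sequence $f$,
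\begin{equation}\label{virial}
\begin{split}
-\frac{\dot\tau}2\sum\psi_xf^2-\sum\psi fDf&=-\frac12\sum(\dot\tau\psi_x-D\psi)f^2-\frac12\sum\nabla\psi\,(\nabla f)^2\\
&\le-c_0\sum\psi_x\big(\eps^2f^2+(\nabla f)^2\big),
\end{split}
\end{equation}
with an absolute constant $c_0>0$. We shall also use
\begin{equation}\label{sob}
\|f\|_{\ell^\infty}^2\le2\|f\|\|\nabla f\|\le\eps\big(\|f\|^2+\eps^{-2}\|\nabla f\|^2\big).
\end{equation}

\begin{lemma}\label{lem:virial}
Let $v_1$ be a solution with $\|v_1\|\le\delta_1\eps^{3/2}$ and energy density $\mathcal H=\chi V(v_1)+\frac12(1-\chi)v_1^2$. If $\delta_1$ is small and $\sum\psi\mathcal H$ is finite, then $\frac{d}{dt}\sum\psi\mathcal H\le-\frac14c_0\eps^2\sum\psi_xv_1^2$.
\end{lemma}

\begin{proof}
Let $f=H'(v_1)$. Then $\partial_t\mathcal H=-fDf$ and $\mathcal H=\frac12f^2+O(|f|^3)$. So the derivative equals the left side of \eqref{virial} up to $O(\sum\psi_x|f|^3)$. Applying \eqref{sob} to $\psi_x^{1/2}f$, we find
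\[
\sum\psi_x|f|^3\le\|f\|\,\|\psi_x^{1/2}f\|_{\ell^\infty}\|\psi_x^{1/2}f\|\le C\delta_1\sum\psi_x\big(\eps^2f^2+(\nabla f)^2\big),
\]
which is absorbed.
\end{proof}

The next estimate is proved in Appendix A.2. Without the forcing and gradient terms it is the uniform linear stability known from \cite{HW08,HW13,Miz13}. We write $\|w\|_+=\|e^{y/4}w\|$ and $\|w\|_{+,1}^2=\|w\|_+^2+\eps^{-2}\|\nabla w\|_+^2$.

\begin{prop}\label{prop:lin}
There are $\delta_2,C>0$ such that the following holds for small $\eps$ and $\beta\in I$. Suppose that on $[t_0,t_1]$ we have $|\dot\tau-c(\eps\beta)|\le\delta_2\eps^2$, $\la w,\zeta_i(y)\ra=0$ for $i=1,2$, and
\[
\dot w+Dw+\eps^2D(\chi\phi w)=l_1(t)\phi'+l_2(t)\partial_\beta\phi+Dg_1+g_2 ,
\]
where $\phi=\phi_\beta$ and its derivatives are evaluated at $y$. Put $\mathcal F=\eps^{-1}\|g_1\|_+^2+\eps^{-3}\|g_2\|_+^2$. Then
\[
\sup_{[t_0,t_1]}\|w\|_+^2+\eps^3\int_{t_0}^{t_1}\|w\|_{+,1}^2\,dt\le C\|w(t_0)\|_+^2+C\int_{t_0}^{t_1}\mathcal F\,dt .
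\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Suppose that \eqref{boot} holds on $[t_0,t_1]$. Since $c(\kappa_+^0)>1+\eps^2/24$, Lemma \ref{lem:mod} allows us to take $\tau=\tau_+$ above. Lemma \ref{lem:virial} gives
\[
\eps^3\int_{t_0}^{t_1}\|v_1\|_{+,\loc}^2\,dt\le C\|\psi_+(t_0)^{1/2}v_0\|^2 .
\]
Equation \eqref{v2} has the form required in Proposition \ref{prop:lin}, with $g_1=-\chi(g-\eps^2\phi v_2)$, and with $-g_2$ the sum of $\ell_-$ and the error term of $\ell_+$ in \eqref{ell}. By \eqref{sob},
\[
\|(|v_1|+|v_2|)v_2\|_+\le(\|v_1\|+\|v_2\|)\|e^{y/4}v_2\|_{\ell^\infty}\le C\delta_1\eps^2\|v_2\|_{+,1}.
\]
So \eqref{ell}, \eqref{g} and Lemma \ref{lem:mod} yield
\begin{equation}\label{forcing}
\mathcal F\le C\eps^3\big(\delta_1^2\|v_2\|_{+,1}^2+\|v_1\|_{+,\loc}^2+\eps^3\Theta^2\big).
\end{equation}
The first term is absorbed when $\delta_1$ is small, and $\eps^6\int\Theta^2dt\le C\omega^2$. As $v_2(t_0)=0$, we conclude that
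\begin{equation}\label{L2t}
\sup_{[t_0,t_1]}\|v_2\|_\alpha^2+\eps^3\int_{t_0}^{t_1}N_\alpha^2\,dt\le C\big(\|\psi_\alpha(t_0)^{1/2}v_0\|^2+\omega^2\big).
\end{equation}
Lemma \ref{lem:energy} now gives \eqref{stab2}. Conservation of $H$ and \eqref{Hexp} give $\|v\|\le C(\|v_0\|+\omega)$, and then $|h(\kappa_\alpha)-h(\kappa_\alpha^0)|\le C\eps^{3/2}(\|v_0\|+\omega)$. Together with $\|v_1\|\le C\|v_0\|$ and Lemma \ref{lem:mod}, this proves \eqref{stab1}. For $\delta_0\ll\delta_1$ these bounds improve \eqref{boot}, so they hold for all $t\ge t_0$.

We turn to the limits. Apply Lemma \ref{lem:virial} along the line $\tau_+^0+K+(1+\eps^2/30)(t-t_0)$, which $\tau_+(t)$ eventually overtakes. We get
\[
\limsup_{t\to\infty}\|\psi_+^{1/2}v_1\|^2\le C\sum_x\psi_+(x-K,t_0)v_0(x)^2,
\]
and the right side tends to zero as $K\to\infty$. By \eqref{L2t}, $\|v_2\|_+\to0$ along a sequence of times. Applying Proposition \ref{prop:lin} and \eqref{forcing} from these times shows that $\|v_2\|_+\to0$. Thus $\|\psi_\alpha^{1/2}v\|\to0$ and $m_\alpha\to0$. Since $\dot E_\alpha$ is integrable, \eqref{Hexp} shows that $\kappa_\alpha$ converges and that $E_\alpha\to h(\bar\kappa_\alpha)$. Because $v\to0$ near both waves, $H(u)-h(\kappa_+)-h(\kappa_-)-H(v)\to0$.

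Finally, suppose that $e^{a|x|}v_0\in\ell^2$. Lemma \ref{lem:virial} with $\psi=e^{y/2}$ shows that $\|v_1\|_+$ decays exponentially, at a rate comparable to $\eps^3$. Apply Proposition \ref{prop:lin} to $w=e^{b\eps^3t}v_2$. The new term $b\eps^3w$ in $g_2$ is absorbed if $b$ is small, so $\|w\|_+$ is bounded.
\end{proof}

\section{The Radiated Energy}

The correction in \eqref{fin3} still sits on top of the waves, and its norm changes as it separates from them. This process is governed by the operator
\begin{equation}\label{A}
\mathcal Aw=\tfrac1{24}\,\partial_y\big(4\beta^2w-w''-12\phi_\beta w\big).
\end{equation}
We solve $w_s=\mathcal Aw$ by means of the classical squared eigenfunctions of KdV \cite{Sachs}.

\begin{lemma}\label{lem:explicit}
For $\beta=\beta_\alpha$ there is a solution $w_\alpha(y,s)$ of $w_s=\mathcal Aw$, of Schwartz class in $y$ locally uniformly in $s$, such that $w_\alpha(\cdot,0)+\mu f_\alpha'$ is a bounded multiple of $\phi_\alpha'$. As $s\to\infty$, uniformly for $\beta_\pm\in I$,
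\[
\|e^{y/4}w_\alpha\|_{L^2}\to0,\qquad\|w_\alpha\|_{L^2}^2\to\mu^2\Gamma_k(\beta_\alpha,\beta_{-\alpha}).
\]
\end{lemma}

\begin{proof}
Let $\mathcal A_0=\frac1{24}(4\beta^2\partial-\partial^3)$ and $\mathcal M=\frac14\partial^2-\beta\tanh(\beta y)\partial+\beta^2\tanh^2\beta y$. Then $\mathcal A\partial\mathcal M=\partial\mathcal M\mathcal A_0$. It suffices to check this on exponentials, for which $\mathcal Me^{2zy}=e^{2zy}(z-\beta\tanh\beta y)^2$. Next, with $\phi=\phi_\beta$,
\begin{gather*}
\mathcal M\phi^j=(j+1)^2\beta^2\phi^j-\tfrac12(2j+1)(j+2)\phi^{j+1},\\
(\beta^2-\tfrac14\partial^2)\phi^j=(1-j^2)\beta^2\phi^j+\tfrac12j(2j+1)\phi^{j+1}.
\end{gather*}
Define $q_1=0$ and $q_{j+1}=\frac{2}{(2j+1)(j+2)}\big((j+1)^2\beta^2q_j-\phi^j\big)$. By induction,
\[
\mathcal Mq_j-\phi^j\in\R\phi,\qquad(\beta^2-\tfrac14\partial^2)q_j=-\frac{j-1}{j+1}\,\phi^j .
\]
Let $q$ be obtained from $-\mu f_\alpha$ by replacing each $\phi^j$ by $q_j$, and put $w_\alpha=\partial\mathcal Me^{s\mathcal A_0}q$. This is a solution with the required initial value.

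After conjugation by $e^{y/4}$, the symbol of $\mathcal A_0$ has real part at most $-\frac1{96}(4\beta^2-\frac1{16})<0$. So $e^{s\mathcal A_0}q$ and its derivatives decay exponentially in the weighted norm, which proves the first limit. The coefficients of $\partial\mathcal M$ differ from those of $\partial(\beta+\frac12\partial)^2$ by $O(e^{y/4})$. Since $e^{s\mathcal A_0}$ is unitary on $L^2$,
\[
\|w_\alpha\|_{L^2}\to\|\partial(\beta+\tfrac12\partial)^2q\|_{L^2}=\|\partial(\beta^2-\tfrac14\partial^2)q\|_{L^2}=|\mu|\,\Gamma_k(\beta_\alpha,\beta_{-\alpha})^{1/2}.\qedhere
\]
\end{proof}

Let $u$ be as in Theorem \ref{thm:main}(iii), with the collision at time $0$. By \eqref{uU}, $u$ satisfies \eqref{fin3}, with $\beta_\alpha=\kappa_\alpha^0/\eps+o(1)$. By {\bf P1}, shifting the lines $\tau_\alpha^\out$ by $O(\eps^{2k-5})$ changes $A_\alpha$ by any prescribed bounded amount. We choose the shifts so that the profiles in \eqref{fin3} become $w_\alpha(\cdot,0)$. For the rest of this section, $S_\alpha$ is the exact traveling wave on the shifted line, and $v=u-S_+-S_-$.

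\begin{lemma}\label{lem:kdv}
For each fixed $M$, uniformly for $T\le t\le M\eps^{-3}$,
\[
\Big\|v(t)-\eps^{2k-2}\sum_\alpha\sigma_\alpha w_\alpha(y_\alpha,\eps^3t)\Big\|=o(\eps^{2k-5/2}).
\]
\end{lemma}

\begin{proof}
Let $z_\alpha=\sigma_\alpha(1-\frac14\eps^2\sigma\phi_\alpha)w_\alpha$, evaluated at $(y_\alpha,\eps^3t)$. Use $\chi=\frac12(1+\sigma)$, $c_+=1+\frac16\eps^2\beta_+^2+O(\eps^4)$ and {\bf P1} to compute
\[
\dot z_++DH''(S_+)z_+=\eps^3\big(\partial_sw_+-\mathcal Aw_+\big)+\eps^3\sigma\big(\tfrac12(\phi_+w_+)'-\tfrac12(\phi_+w_+)'\big)+o(\eps^{5/2})=o(\eps^{5/2})
\]
in $\ell^2$. Replacing $H''(S_+)$ by $H''(\Sigma)$, where $\Sigma=S_++S_-$, adds at most $C\|S_-z_+\|\le C_M\eps^{3/2}(1+\eps t)^{-2}$. The same holds for $z_-$.

Put $z=v-\eps^{2k-2}(z_++z_-)$, so that $\|z(T)\|=o(\eps^{2k-5/2})$. Then $\dot z=-DH''(\Sigma)z+F$, where
\[
\|F\|\le o(\eps^{2k+1/2})+C_M\eps^{2k-1/2}(1+\eps t)^{-2}+Ce^{-at}+C\|v\|^2 .
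\]
As long as $\|v\|\le\eps^{2k-3}$, the integral of $\|F\|$ from $T$ is $o(\eps^{2k-5/2})$, because $k\ge4$. The form $Q=\la H''(\Sigma)z,z\ra$ is comparable to $\|z\|^2$, and $\dot Q\le C\eps^3Q+C\|F\|Q^{1/2}$. Gronwall's inequality gives $\|z\|=o(\eps^{2k-5/2})$, which also closes the assumption on $\|v\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
The numbers $\bar\kappa_\alpha$ are determined by the local limits of $u$, so we may compute them by applying Theorem \ref{thm:stab} from the time $t_2=M\eps^{-3}$. At that time $\omega$ is exponentially small. Put $\eta(M)=\sum_\alpha\|e^{y/4}w_\alpha(M)\|_{L^2}^2$. By Lemma \ref{lem:kdv} and \eqref{stab2},
\begin{equation}\label{tail}
|h(\bar\kappa_\alpha)-E_\alpha(t_2)|\le C\eps^{4k-5}(\eta(M)+o(1)),
\end{equation}
with $C$ independent of $M$. Since $\frac12\Z$ has density two, \eqref{Hexp} gives
\[
H(u)-E_+(t_2)-E_-(t_2)=\eps^{4k-5}\Big(\sum_\alpha\|w_\alpha(M)\|_{L^2}^2+o(1)\Big).
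\]
Let $\eps\to0$ and then $M\to\infty$, and use Lemma \ref{lem:explicit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pure}(iii)]
Here $u=U$. To divide the loss between the waves we use an almost conserved momentum. Choose a polynomial $\mathsf p$ such that $\mathsf p(\sin^2\frac\xi2)\sin\xi=\xi+O(\xi^{4k+2})$, and let $K$ be the operator with symbol $\mathsf p(\sin^2\frac\xi2)\cos\frac\xi2$. It is a finite symmetric combination of shifts by odd multiples of $\frac12$, so $K\sigma=-\sigma K$. On functions of a real variable, $DK-\partial_x$ and $K\Av-1$ have symbols $O(\xi^{4k+1})$. Put $\mathcal P(u)=\frac12\la u,Ku\ra$. As $DK$ is skew-adjoint,
\[
\frac{d}{dt}\mathcal P(u)=\la H'(u),DKu\ra=\sum_{x\in\Z}n(u)\,DKu .
\]
The equations $r_t=-Dp$, $p_t=-DV'(r)$ make sense for $x\in\R$. Since $V$ is smooth, {\bf P1} and {\bf P2} hold in Sobolev spaces of any order $m$. So the contraction argument for \eqref{zeq} can be run on $\R$ with the norm $\sum_{j\le m}\eps^{-j}\|\partial_x^jf\|_{L^2}$, in which products satisfy the algebra inequality with constant $C\eps^{1/2}$. By uniqueness, for $t\le T$ the values of $U$ on $\Z$ are those of a function $r$ with $\|\partial_x^jr\|_{L^2}\le C_j\eps^{j+3/2}$ for $j\le m$. We take $m$ large. We may then replace $DKu$ by $r_x$ with error $O(\eps^{4k+2})$. By Poisson summation, $\sum_\Z n(r)r_x=O(\eps^{4k+2})$, since $\int n(r)r_x=0$. Hence $\mathcal P(U(T))-\mathcal P(U(-T))=O(\eps^{4k})$.

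The same argument shows that $\mathcal P(S_\alpha(\kappa,\tau))$, which has period one in $\tau$, is independent of $\tau$ up to $O(\eps^{4k})$. Also, \eqref{profile} gives $KS_\alpha=\alpha c_\alpha^{-1}H'(S_\alpha)+O(\eps^{4k})$. Let $j_\alpha=\la H'(S_\alpha),v\ra$ at time $T$, and let $e_\alpha=\eps^{4k-5}\|w_\alpha(0)\|_{L^2}^2$. Comparing $H$ and $\mathcal P$ at the times $\pm T$, we obtain
\[
j_++j_-+e_++e_-=o(\eps^{4k-5}),\qquad \frac{j_+}{c_+}-\frac{j_-}{c_-}+e_+-e_-=o(\eps^{4k-5}).
\]
Therefore $E_\alpha(T)=h(\kappa_\alpha)-e_\alpha+o(\eps^{4k-5})$. On $[T,t_2]$ we use \eqref{Edot} with $\ell_\alpha=0$. By Lemma \ref{lem:kdv} and the identity $\frac{d}{ds}\int w^2=-\frac12\int\phi'w^2$,
\begin{align*}
E_\alpha(t_2)-E_\alpha(T)&=\eps^{4k-5}\Big(\frac12\int_0^M\!\!\int\phi_\alpha'w_\alpha^2\,dy\,ds+o(1)\Big)\\
&=e_\alpha-\eps^{4k-5}\big(\|w_\alpha(M)\|_{L^2}^2+o(1)\big).
\end{align*}
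Combine this with \eqref{tail} and Lemma \ref{lem:explicit}.
\end{proof}

\section{Elastic Collisions and the Proof of Theorem \ref{thm:rigid}}

Let $\tilde r=D^2L$ be the strain of the Toda two-soliton \eqref{tau}, and put $s_\pm=\sech^2\xi_\pm$. Computing $L_{tt}$ gives
\begin{equation}\label{strain}
e^{\tilde r}-1=\frac{\sum_\alpha\sinh^2\kappa_\alpha\,s_\alpha(1-\lambda^2\theta_{-\alpha}^2)+2\lambda\sinh\kappa_+\sinh\kappa_-\,s_+s_-}{(1-\lambda\theta_+\theta_-)^2}.
\end{equation}
Thus $\tilde r$ is positive and small. If $V=\tilde V$ on $[0,r_0]$, then $\tilde u$ solves \eqref{FPU}, and the collision is elastic by \eqref{todaasym}.

Conversely, assume that all the collisions in Theorem \ref{thm:rigid} are elastic. By Theorem \ref{thm:main}(iii), applied for $k=4,5,\dots$ in turn, $W$ vanishes to infinite order at $0$. We shall derive an integral equation for $W$ and show that it has no nonzero solution of this kind.

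Parametrize the waves by
\[
\cosh\kappa_+=1+\varsigma\nu,\qquad\cosh\kappa_-=1+\varsigma(1-\nu),\qquad\tfrac12\le\nu\le\tfrac23,
\]
with $\varsigma$ small, and take $\eps=\frac12\sqrt\varsigma$ and $I=[1,3]$. The point of this choice is that the value of $\tilde r$ at $\xi_\pm=0$ is $r_*=2\log(1+\varsigma)$, which does not depend on $\nu$. By \eqref{strain},
\begin{equation}\label{calR}
\mathcal R:=\tilde r/r_*=\big(\nu+\varsigma B_+\big)s_++\big(1-\nu+\varsigma B_-\big)s_-,
\end{equation}
where $B_\pm$ are smooth functions of $(\theta_+,\theta_-,\nu,\varsigma)$ for $\theta_\pm\in[-1,1]$ and small $\varsigma\ge0$. Also $\mathcal R$ is even in $(\xi_+,\xi_-)$. So for small $\varsigma$ the set $\{\mathcal R\ge0.8\}$ is compact, and its only critical point is the nondegenerate maximum $\mathcal R(0,0)=1$.

Let $\Omega=\|W\|_{C^4[0,r_*]}$. If $\Omega=0$ for some $\varsigma$ we are done. So assume $\Omega>0$, and note that $\Omega=O(\eps^N)$ for every $N$.

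\subsection{A Necessary Condition}

Let $\partial_*=\varsigma^{-1}\partial_\nu$, so that $\partial_*\kappa_\alpha=\alpha/\sinh\kappa_\alpha$. For a Toda soliton $\tilde R$ of speed $c$, define
\[
\mathsf b=\int W(\tilde R)\,dx,\qquad\mathsf m=\frac1{c^2-1}\Big(\int W'(\tilde R)\,dx-\frac c2\,\partial_c\mathsf b\Big).
\]
Write $\mathsf b_\alpha,\mathsf m_\alpha$ for the values at $\kappa_\alpha$, and put $\mathcal B=\int\big(\int W(\tilde r)\,dx-\mathsf b_+-\mathsf b_-\big)dt$.

\begin{lemma}\label{lem:necessary}
If the solution $U$ of Theorem \ref{thm:finite} is elastic for every $x_0$, then
\begin{equation}\label{necessary}
\partial_*\mathcal B=2\sum_\alpha\Big[\partial_*d_\alpha\,\partial_c\mathsf b_\alpha+\alpha\Big(\frac{\cosh\kappa_{-\alpha}-c_\alpha}{\sinh\kappa_{-\alpha}}-2d_\alpha\Big)\mathsf m_\alpha\Big]+O(\Omega^{3/2}).
\end{equation}
\end{lemma}

\begin{proof}
Let $T'=20\eps^{-1}|\log\Omega|$. Powers of $\eps^{-1}$ and of $T'$, and the factor $e^{C\eps^{3/2}T'}$, are all $\Omega^{-o(1)}$. We write $\simeq$ for equality up to $\Omega^{2-o(1)}$.

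\emph{Single waves.} By {\bf P2}, $\varrho=R-\tilde R$ and $P-\tilde P$ are exponentially localized and of size $\Omega^{1-o(1)}$. With $F=e^{\tilde R}\varrho+W'(\tilde R)$, equation \eqref{profile} gives $c^2\varrho\simeq\Av^2F$ and $c(P-\tilde P)\simeq\Av F$. Differentiating the Toda profile equation gives $c^2\partial_c\tilde R+2c\tilde R=\Av^2(e^{\tilde R}\partial_c\tilde R)$. Pairing this with $F$, we find $\int F\tilde R\simeq-\frac c2\partial_c\mathsf b$. Using \eqref{profile} again, and then $c^2\int\varrho\simeq\int F$, we obtain
\begin{equation}\label{single}
\int\varrho\,(e^{\tilde R}-1)\simeq\int(P-\tilde P)\tilde P\simeq-\frac c2\,\partial_c\mathsf b,\qquad\int\varrho\simeq\mathsf m,\qquad\int(P-\tilde P)\simeq c\,\mathsf m .
\end{equation}

\emph{Consequences of elasticity.} Since $\mathcal E=0$, we have $\|v(t)\|\to0$ as $t\to+\infty$. By Theorem \ref{thm:pure}(i), the time reversal of $U$ is a time translate of a solution from Theorem \ref{thm:finite}. By \eqref{ident} and Theorem \ref{thm:main}(i), its collision point corresponds to $(x_0,0)$ up to $O(1)$. So an estimate like \eqref{fin1} holds as $t\to+\infty$, for waves with parameters $\bar\kappa_\alpha$ which move on straight lines.

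This allows us to use the conserved quantities
\[
\sum\chi U,\qquad\sum(1-\chi)U,\qquad\sum\chi xU-t\sum(1-\chi)U .
\]
On a wave $S_\alpha(\kappa,\gamma+\alpha ct)$ they take the values $M$, $\alpha cM$ and $M\gamma$, where $M(\kappa)=\int R$. By {\bf P1}, $M$ and $cM$ are strictly increasing in $\kappa$. The first two laws therefore give $\bar\kappa_\alpha=\kappa_\alpha$. Write the outgoing lines as $\tau_\alpha^\out+\gamma_\alpha$. The third law then reads $\sum_\alpha M(\kappa_\alpha)(2\alpha d_\alpha+\gamma_\alpha)=0$.

Let $z=U-\tilde u$. By \eqref{fin1}, \eqref{todaasym} and {\bf P2}, $\|z(-T')\|\le\Omega^{1-o(1)}$. Since $|W'(\tilde r)|\le\Omega\tilde r$, Gronwall's inequality extends this bound to $|t|\le T'$. By \eqref{ident} it follows that $|\gamma_\alpha|\le\Omega^{1-o(1)}$. Now $M(\kappa_\alpha)\simeq2\kappa_\alpha+\mathsf m_\alpha$ and $\kappa_+d_+=\kappa_-d_-$, so
\begin{equation}\label{center}
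\sum_\alpha\kappa_\alpha\gamma_\alpha\simeq-\sum_\alpha\alpha\,d_\alpha\mathsf m_\alpha .
\end{equation}
Moreover, in $\ell^1$ we have $z\simeq\sum_\alpha(S_\alpha-\tilde S_\alpha)^\inn$ at $t=-T'$, and $z\simeq\sum_\alpha(S_\alpha-\tilde S_\alpha+\gamma_\alpha\partial_\tau\tilde S_\alpha)^\out$ at $t=T'$.

\emph{The identity.} The bounded sequence $\Xi=\partial_*\Pi$ satisfies $D\Xi=\partial_*\tilde u$ and $\dot\Xi=-\tilde H''(\tilde u)D\Xi$. Also $\dot z\simeq-D[\tilde H''(\tilde u)z+\chi W'(\tilde u)]$. Hence $\frac{d}{dt}\la z,\Xi\ra\simeq\partial_*\sum_\Z W(\tilde r)$. Integrate over $|t|\le T'$ and average over $x_0\in[0,1]$, which turns lattice sums into integrals. The right side becomes $\partial_*\mathcal B+2T'\partial_*(\mathsf b_++\mathsf b_-)$.

It remains to evaluate $\la z,\Xi\ra$ at $t=\pm T'$. There $\Xi\simeq\partial_*(\Pi_++\Pi_-)$, where $\Pi_\alpha$ is given by \eqref{tau} with $L$ replaced by $\log\cosh\kappa_\alpha(x-\tau_\alpha)$, and $\tau_\alpha$ is the outgoing or incoming line. The profiles of $\Pi_\alpha$ are odd about $\tau_\alpha$. As $x\to+\infty$ they tend to $\alpha\sinh\kappa_\alpha$ on $\Z$ and to $\kappa_\alpha$ off $\Z$. Furthermore $\partial_\tau\Pi_\alpha=-\alpha c_\alpha^{-1}\tilde H'(\tilde S_\alpha)$. There are three kinds of terms.
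\begin{enumerate}
\item Pair $S_\alpha-\tilde S_\alpha$ with $\partial_*\Pi_\alpha$. The $\kappa$-derivative of $\Pi_\alpha$ contributes nothing to the average, by parity. Since $\partial_*\tau_\alpha=\pm\alpha(T'\partial_*c_\alpha+\partial_*d_\alpha)$, \eqref{single} shows that the $\tau$-derivative contributes $\pm(T'\partial_*\mathsf b_\alpha+\partial_*d_\alpha\,\partial_c\mathsf b_\alpha)$.
\item Pair $S_\alpha-\tilde S_\alpha$ with $\partial_*\Pi_{-\alpha}$, which may be replaced by its limit. By \eqref{single} this contributes $\pm\alpha\,\mathsf m_\alpha(\cosh\kappa_{-\alpha}-c_\alpha)/\sinh\kappa_{-\alpha}$.
\item At $t=T'$ we have $\partial_\tau\tilde S_\alpha=-\alpha c_\alpha^{-1}D\tilde H'(\tilde S_\alpha)$, and the Toda energy is $\tilde h=\sinh2\kappa-2\kappa$. So $\gamma_\alpha\la\partial_\tau\tilde S_\alpha,\Xi\ra\simeq\gamma_\alpha\alpha c_\alpha^{-1}\partial_*\tilde h(\kappa_\alpha)=4\kappa_\alpha\gamma_\alpha$. By \eqref{center} these terms add up to $-4\sum_\alpha\alpha d_\alpha\mathsf m_\alpha$, for every $x_0$.
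\end{enumerate}
Subtract the value at $-T'$ from the value at $T'$. The terms proportional to $T'$ cancel those found above, and \eqref{necessary} remains.
\end{proof}

\subsection{Solving the Integral Equation}

Let $W_1(r)=\int_0^rW$ and $G(\mathsf u)=W_1(r_*\mathsf u)/r_*$, so that $G'(\mathsf u)=W(r_*\mathsf u)$.

\begin{lemma}\label{lem:volterra}
If \eqref{necessary} holds for all $\nu\in[\frac12,\frac23]$, then
\[
|G(1)|\le C\int_{0.8}^1|G(\mathsf u)|\,d\mathsf u+CG_*+C\Omega^{3/2},\qquad\text{where }G_*=\sup_{0<\mathsf u\le0.9}\mathsf u^{-3}|G(\mathsf u)| .
\]
\end{lemma}

\begin{proof}
Fix a nonzero $\vartheta\ge0$ in $C_c^\infty(\frac12,\frac23)$. Multiply \eqref{necessary} by $\varsigma^2\vartheta(\nu)$ and integrate in $\nu$. The left side becomes $-\varsigma\int\vartheta'\mathcal B\,d\nu$. The averaging in $\nu$ smooths every contribution except that of the maximum of $\tilde r$, as we now show.

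\emph{Terms involving one wave.} In \eqref{necessary} the coefficient of $\partial_c\mathsf b_\alpha$ is $O(\eps^{-1})$ and that of $\mathsf m_\alpha$ is $O(\eps)$, together with their $\nu$-derivatives. On functions of $\kappa_\alpha$, $\partial_c$ is $\partial_\nu$ times a factor of order $\eps^{-2}$. Let $\mathcal R_\alpha=r_*^{-1}\log(1+\sinh^2\kappa_\alpha\sech^2Y)\le\frac34$. Changing variables to $Y=\kappa_\alpha x$, we see that the sum in \eqref{necessary} gives terms
\[
\iint A(\nu)\,G^{(j)}(\mathcal R_\alpha)\,dY\,d\nu,\qquad j=1,2,
\]
where $A$ is compactly supported and has uniformly bounded derivatives. We have $|\partial_\nu\mathcal R_\alpha|\ge\mathcal R_\alpha/C$ and $|\partial_\nu^i\mathcal R_\alpha|\le C_i\mathcal R_\alpha$. Integrating by parts $j$ times in $\nu$ bounds each term by $C\iint|G(\mathcal R_\alpha)|\mathcal R_\alpha^{-2}\le CG_*$.

\emph{A formula for $\mathcal B$.} Put $\mathcal J[F]=\iint\xi_+\xi_-\,\partial_{\xi_+}\partial_{\xi_-}F(\mathcal R)\,d\xi_+d\xi_-$. Then
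\begin{equation}\label{BJ}
(c_++c_-)\mathcal B=\frac{\mathcal J[G']}{\kappa_+\kappa_-}+2\sum_\alpha d_\alpha\mathsf b_\alpha .
\end{equation}
To see this, use the coordinates $X_\pm=\xi_\pm/\kappa_\pm$, in which $dX_+dX_-=(c_++c_-)\,dx\,dt$. The left side of \eqref{BJ} is the limit as $\Lambda\to\infty$ of $\iint W(\tilde r)\,dX-2\Lambda(\mathsf b_++\mathsf b_-)$, the integral being taken over the strip $|X_+-X_-|\le\Lambda$. If we take it over the square $|X_\pm|\le\Lambda$ instead, integration by parts shows that the limit is $\mathcal J[G']/\kappa_+\kappa_-$. Each wave leaves the square at two places, displaced by $\pm d_\alpha$, and at each the strip adds $d_\alpha\mathsf b_\alpha$. This proves \eqref{BJ}. The sum in \eqref{BJ} is bounded as in the previous step.

Now split $G'=F_0+F_1$ by a fixed smooth cutoff, with $F_0$ supported in $\mathsf u\le0.9$ and $F_1$ in $\mathsf u\ge0.8$.

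\emph{The lower part.} By \eqref{calR}, the contribution of $\mathcal J[F_0]$ is a sum of terms $\iiint A\,G^{(j)}(\mathcal R)\,d\xi_+d\xi_-d\nu$ with $j\le3$. Here $A$ is supported in $\{\mathcal R\le0.9\}$, has compact support in $\nu$, and is $O(e^{-|\xi_+|-|\xi_-|})$ with all its derivatives. The vector field
\[
Z=-\theta_+\partial_{\xi_+}-\theta_-\partial_{\xi_-}+(s_+-s_-)\partial_\nu
\]
satisfies
\[
Z\mathcal R=2\nu s_+\theta_+^2+2(1-\nu)s_-\theta_-^2+(s_+-s_-)^2+O(\varsigma\mathcal R).
\]
On $\{\mathcal R\le0.9\}$ this is at least $\mathcal R/C$, while all derivatives of $\mathcal R$ are $O(\mathcal R)$. Integrating by parts $j$ times along $Z$ bounds each term by $CG_*$.

\emph{The upper part.} Since $F_1(\mathcal R)$ has compact support in $(\xi_+,\xi_-)$,
\[
\mathcal J[F_1]=\iint F_1(\mathcal R)\,d\xi_+d\xi_-=\int_{0.8}^1F_1(\mathsf u)\mathcal K(\mathsf u)\,d\mathsf u,\qquad\mathcal K(\mathsf u)=-\frac{d}{d\mathsf u}\operatorname{area}\{\mathcal R>\mathsf u\}.
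\]
By the Morse lemma, $\mathcal K$ is uniformly $C^1$ on $[0.8,1]$, and $\mathcal K(1)=\pi/\sqrt{\nu(1-\nu)}+o(1)$. One integration by parts gives $\mathcal J[F_1]=\mathcal K(1)G(1)+O(\int_{0.8}^1|G|)$. Since $\varsigma/(\kappa_+\kappa_-(c_++c_-))\to1/(4\sqrt{\nu(1-\nu)})$, the coefficient of $G(1)$ in $-\varsigma\int\vartheta'\mathcal B\,d\nu$ tends to
\[
-\frac\pi4\int\frac{\vartheta'(\nu)}{\nu(1-\nu)}\,d\nu=\frac\pi4\int\vartheta(\nu)\,\frac{2\nu-1}{\nu^2(1-\nu)^2}\,d\nu>0 .
\]
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
For $N\ge3$ let $M_N(r)=\sup_{0<r'\le r}|W_1(r')|/r'^N$, which is finite because $W_1$ is flat at $0$. Lemma \ref{lem:volterra} holds for every small $r_*$, and gives
\[
r_*^{-N}|W_1(r_*)|\le C\big(N^{-1}+0.9^{N-3}\big)M_N(r_*)+Cr_*^{-N}\Omega^{3/2},
\]
with $C$ independent of $N$. Fix $N$ so large that the first coefficient is at most $\frac14$. Let $m_*=\sup_{[0,r_*]}|W_1|$. Extend $W_1|_{[0,r_*]}$ by zero to a smooth function on $(-\infty,r_*]$. The Landau-Kolmogorov inequality on a half-line, with $30$ derivatives, gives $\Omega\le Cm_*^{5/6}$. So the last term above is at most $Cm_*^{1/4}M_N(r_*)$, and this is at most $\frac14M_N(r_*)$ for small $r_*$. Taking the supremum over $r_*\le r_0$, with $r_0$ small, gives $M_N(r_0)\le\frac12M_N(r_0)$. Hence $W=0$ on $[0,r_0]$.
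\end{proof}

\appendix
\section{Uniform Estimates in the KdV Limit}

\subsection{The Wave Profiles}

\begin{proof}[Proof of {\bf P1} and {\bf P2}]
As in \cite{FP1}, eliminating $P$ from \eqref{profile} gives $\Phi=\mathcal L_\eps N_\eps(\Phi)$. Here $N_\eps(\Phi)=\eps^{-4}n(\eps^2\Phi)$, and $\mathcal L_\eps$ has the symbol
\[
\frac{\eps^2\sinc^2(\eps\xi/2)}{c(\eps\beta)^2-\sinc^2(\eps\xi/2)} .
\]
On the strip $|\operatorname{Im}\xi|\le1$, this symbol and its $\beta$-derivative converge uniformly to $12/(\xi^2+4\beta^2)$ and its $\beta$-derivative. On bounded sets this follows from Taylor's theorem, since $2\beta>1$. For large $|\xi|$ all these functions are $O(|\xi|^{-2}+\eps^2)$. So $\mathcal L_\eps$ converges in operator norm on $X$, with its $\beta$-derivative, to $\mathcal L_0=12(4\beta^2-\partial^2)^{-1}$. Since $n\in C^3$, the map $N_\eps$ is $C^1$ on $X$. It converges to $\frac12\Phi^2$ with its derivative, uniformly on bounded sets.

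The limiting equation is solved by $\phi_\beta$. The operator $1-\mathcal L_0\phi_\beta$ is a compact perturbation of the identity. It is injective on $X$, because the decaying solutions of $f''=(4\beta^2-12\phi_\beta)f$ are the multiples of the odd function $\phi_\beta'$. The implicit function theorem now gives {\bf P1} for $\Phi$.

Subtracting the equations for $\Phi$ and $\tilde\Phi$, we find
\[
(1-\mathcal L_0\phi_\beta+o(1))(\Phi-\tilde\Phi)=\eps^{-4}\mathcal L_\eps W'(\eps^2\tilde\Phi).
\]
By {\bf H$_k$}, $\eps^{2-2k}W'(\eps^2\tilde\Phi)\to\mu\phi_\beta^{k-1}/(k-1)!$ in $X$. This gives {\bf P2} for $\Phi$, with
\[
\rho_\beta=\frac{\mu}{(k-1)!}\,(1-\mathcal L_0\phi_\beta)^{-1}\mathcal L_0\phi_\beta^{k-1}.
\]
The regularity of $\rho_\beta$ follows from the differential equation which it solves. Finally $\Psi=c^{-1}\Av_\eps(\Phi+\eps^2N_\eps(\Phi))$, where $\Av_\eps$ averages over intervals of length $\eps$. These operators are uniformly bounded on $X$ and converge strongly to the identity, which gives the statements about $\Psi$. If $V$ is smooth, $H^2$ may be replaced by any $H^m$.
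\end{proof}

\subsection{The Linear Estimate}

We use the following theorem of Pego and Weinstein \cite[Theorem 4.2]{PW}, stated in our normalization. Let $0<\hat a<2\beta/\sqrt3$. The operator \eqref{A} generates a $C_0$ semigroup on $L^2(e^{2\hat ay}dy)$. This space is the direct sum of the invariant subspaces $\operatorname{span}\{\phi_\beta',\partial_\beta\phi_\beta\}$ and $\{w:\int w\zeta_1=\int w\zeta_2=0\}$. On the second, $\|e^{s\mathcal A}\|\le K_0e^{-b_0s}$ for some $K_0,b_0>0$. We take $\hat a=\frac14$.

\begin{proof}[Proof of Proposition \ref{prop:lin}]
For a smooth function $\zeta(y)$, the equation gives
\begin{equation}\label{test}
\frac{d}{dt}\la w,\zeta\ra=\la w,D\zeta-\eps\dot\tau\zeta'\ra+\la\eps^2\chi\phi w-g_1,D\zeta\ra+\la l_1\phi'+l_2\partial_\beta\phi+g_2,\zeta\ra ,
\end{equation}
and $D\zeta-\eps\dot\tau\zeta'=\eps^3\big(\frac1{24}\zeta'''-\frac16\beta^2\zeta'+O(\delta_2+\eps^2)\big)$. Taking $\zeta=\zeta_i$, as in Lemma \ref{lem:mod}, we get
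\begin{equation}\label{l}
\eps^{-1/2}|l|\le C\big(\eps^3\|w\|_++\eps\|g_1\|_++\|g_2\|_+\big).
\end{equation}
Now differentiate $\|w\|_+^2$. Use \eqref{virial} with $\psi=e^{y/2}$, the bound $\|\psi^{-1/2}D(\psi w)\|\le C\eps\|w\|_{+,1}$, \eqref{l} and Young's inequality. This gives, with some $c_1>0$,
\begin{equation}\label{diss}
\frac{d}{dt}\|w\|_+^2+c_1\eps^3\|w\|_{+,1}^2\le C\eps^3\|e^{-|y|/2}w\|^2+C\mathcal F .
\end{equation}
By Gronwall's inequality, the proposition holds on intervals of length at most $M\eps^{-3}$, with a constant depending on $M$. It is therefore enough to find $M$ and $C_1$ such that on every interval $[t,t+M\eps^{-3}]\subset[t_0,t_1]$,
\begin{equation}\label{contract}
\|w(t+M\eps^{-3})\|_+^2\le\tfrac12\|w(t)\|_+^2+C_1\int_t^{t+M\eps^{-3}}\mathcal F ,
\end{equation}
for then we can sum over consecutive intervals. By compactness of $I$, we need only do this for $\beta$ near a given $\beta_*$.

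Fix $M$, to be chosen below, and suppose that \eqref{contract} fails for every choice of $C_1$, $\delta_2$, the bound on $\eps$, and the neighborhood of $\beta_*$. Use the time $s=\eps^3t$, translated to start at $0$. After normalizing, we obtain a sequence of solutions with $\eps\to0$, $\delta_2\to0$, $\beta\to\beta_*$, $\int\mathcal F\,dt\to0$, $\|w\|_+\le1$ at $s=0$, and $\|w\|_+^2>\frac12$ at $s=M$.

Let $\hat w(y,s)$ be the piecewise linear interpolant of $(2/\eps)^{1/2}w$. By \eqref{diss}, $e^{y/4}\hat w$ is bounded in $L^\infty(0,M;L^2)\cap L^2(0,M;H^1)$. By \eqref{l}, $\eps^{-7/2}l$ is bounded in $L^2(0,M)$. By \eqref{test}, $\eps^{1/2}\la w,\zeta\ra$ is bounded in $H^1(0,M)$ for each $\zeta\in C_c^\infty$. So along a subsequence, $e^{y/4}\hat w$ converges weakly in $L^2$ for each $s$, and strongly in $L^2(0,M;L^2_{\loc})$. Call the limit $e^{y/4}\bar w$.

In \eqref{test} write $\chi=\frac12(1+\sigma)$. Summation by parts gives $\eps^{1/2}|\la\sigma w,\phi\zeta'\ra|\le C\eps\|w\|_{+,1}$, so the term with $\sigma$ disappears in the limit. We find that $\bar w$ is a weak solution of
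\[
\bar w_s=\mathcal A\bar w+\bar l_1\phi'+\bar l_2\partial_\beta\phi,\qquad\int\bar w\zeta_1=\int\bar w\zeta_2=0,\qquad\|e^{y/4}\bar w(0)\|_{L^2}\le1,
\]
with $\beta=\beta_*$ and $\bar l\in L^2(0,M)$. Weak solutions are given by Duhamel's formula. Projecting onto the second invariant subspace removes the forcing, so $\|e^{y/4}\bar w(s)\|_{L^2}\le K_0e^{-b_0s}$.

Since $e^{-|y|/2}\le e^{-|y|/4}e^{y/4}$, the functions $e^{-|y|/2}\hat w$ converge strongly in $L^2((0,M)\times\R)$. Integrating \eqref{diss} and passing to the limit, we obtain
\[
\frac12\le e^{-c_1M}+CK_0^2\int_0^Me^{-c_1(M-s)-2b_0s}\,ds .
\]
The constants here do not depend on $M$, so this is false for large $M$. For such $M$, \eqref{contract} holds.
\end{proof}

\end{document}
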